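\documentclass{amsart}
\usepackage{fullpage,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\C}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}\newcommand{\fb}{\mathfrak{b}}\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fl}{\mathfrak{l}}\newcommand{\fp}{\mathfrak{p}}\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}\newcommand{\fD}{\mathfrak{D}}\newcommand{\fN}{\mathfrak{N}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cG}{\mathcal{G}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}\newcommand{\bh}{\mathbf{h}}\newcommand{\bL}{\bar L}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Nrd}{Nrd}\DeclareMathOperator{\ha}{ha}

\begin{document}

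\title{Ceresa cycles of Shimura curves and algebraic equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a totally real field $F$. We prove that the Ceresa cycle and the modified diagonal cycle have infinite order modulo algebraic equivalence for all but finitely many of the compact Shimura curves attached to Eichler orders over $F$. When the level is squarefree, their Hecke translates span subspaces of the Griffiths groups whose dimension is at least a fixed power of the genus. The proof evaluates a height pairing between translates of the diagonal asymptotically. The main term comes from one auxiliary prime of good reduction.
\end{abstract}

\maketitle

\section{Introduction}

A smooth projective curve $X$ with Jacobian $J$ gives rise to two homologically trivial $1$-cycles: the Ceresa cycle $X-[-1]_*X$ on $J$, and the modified diagonal on $X^3$ of Gross, Kudla and Schoen \cite{GK,GS}. Modulo algebraic equivalence, neither depends on a base point. Ceresa \cite{Ce} showed that the first class has infinite order for a very general curve of genus at least $3$, but his argument does not apply to any particular curve over a number field. The first such example, the Fermat quartic, is due to Harris and Bloch \cite{Ha,Blo}. This paper answers the question for all but finitely many compact Shimura curves of Eichler level over a given totally real field.

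Earlier work on Shimura curves is mostly about rational equivalence. Qiu and Zhang \cite{QZ} found examples where the cycles vanish, and Qiu conjectured that there are only finitely many \cite[Conjecture 1.2.2]{Qi}. Kerr, Li, Qiu and Yang \cite{KLQY} proved non-vanishing in the Chow group for a large family of modular curves, and Lupoian and Rawson \cite{LR} did so for $X_0(N)$ for all large $N$. Both papers use Chow--Heegner points. Jorgenson, Kramer, Smajlovi\'c and Spilioti \cite{JKSS} showed that the height of the modified diagonal of $X_0(N)$ is asymptotic to $\frac52g\log N$ for squarefree $N$ prime to $6$.

None of this rules out algebraic triviality, since an algebraically trivial cycle can have nonzero Chow--Heegner points and positive height. In another direction, Shnidman and Sweeting \cite{SS} prove non-vanishing modulo algebraic equivalence for many curves, by combining an invariant of a bad fibre with bounds for torsion in Galois cohomology. To our knowledge the question modulo algebraic equivalence has been open for the family of compact Shimura curves, even over $\Q$.

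\subsubsection*{Notation and conventions.}
We fix a totally real field $F$, with narrow Hilbert class field $H$. Implied constants depend only on $F$ and on $\ep>0$. The letters $A$ and $\eta$ denote positive constants which depend only on $F$ and may change from line to line.

Let $B$ be a quaternion division algebra over $F$ which is split at exactly one real place, and let $\fD$ be its discriminant. For an Eichler order $\cO$ of level $\fN$ prime to $\fD$, put $U=\hat\cO^\times$ and let $X_U$ be the corresponding Shimura curve. We write $X$ for a geometrically connected component of $X_U$; it is defined over $H$. Its genus is $g$, and we put $M=N(\fD\fN)$. The hyperbolic area of $X$ is $M^{1+o(1)}$. We write $\Delta\subset X^3$ for the small diagonal.

Heights are normalized relative to $F$. Thus a local term at a place $v$ is an average over the $F$-embeddings of a field of definition into $\C_v$, and we estimate each embedding separately. At finite places we use Berkovich spaces over $\C_v$. For $x,y\in X^{\rm an}$, the point $x\otimes y$ of $(X\times X)^{\rm an}$ is given by the tensor product norm; it is the largest seminorm lying over $(x,y)$.

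\subsubsection*{Heights and algebraic equivalence.}
An algebraically trivial cycle comes from the Jacobian of some curve. Its height pairings therefore see only the part of $H^3(X^3)$ that looks like $H^1$ of a curve. For a Shimura curve this part is killed by a Vandermonde polynomial in a single Hecke operator. In Section \ref{sec:heights} we use this to reduce the problem to the non-vanishing of certain triple intersection numbers on $X\times X$, of the kind introduced by Zhang \cite{Z3}.

\subsubsection*{The auxiliary prime.}
A self-pairing would involve the self-intersection of the dualizing sheaf, and with it all the bad fibres. We avoid this by inserting a Hecke correspondence $C_\fl$ at an auxiliary prime $\fl$. This correspondence meets the diagonal properly in characteristic zero, but contains it modulo $\fl$. The fibre at $\fl$ then contributes a term of size $g$, given by a positive definite form on the Hecke algebra. In Section \ref{sec:local} we show that all the other terms are smaller. This uses spectral gaps at the real places and at the primes dividing $\fD$, the reduction of Shimura curves at the primes dividing $\fN$, and the Gross--Zagier formula of \cite{YZZ} to bound heights of CM points.

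\subsubsection*{Our results.}
For a variety $Y$ over $H$, the Griffiths group is the group of homologically trivial $1$-cycles on $Y_\C$ modulo algebraic equivalence. Let $r(Y)$ be the rank of the subgroup generated by cycles defined over $H$. With $F$ fixed, we let the following data vary:
\begin{itemize}
\item the division algebra $B$;
\item the level $\fN$, prime to $\fD$;
\item the component $X$ of the Shimura curve, with Jacobian $J$.
\end{itemize}

\begin{thm}\label{thm:main}
There is a constant $\delta>0$, depending only on $F$, for which the following hold.
\begin{enumerate}
\item For all but finitely many pairs $(B,\fN)$, the Ceresa cycle and the modified diagonal of $X$ have infinite order modulo algebraic equivalence. So do those of every curve dominating $X$.
\item The ranks $r(J)$ and $r(X^3)$ tend to infinity with $M$.
\item If $\fN$ is squarefree and $M$ is sufficiently large, then $r(J)\ge g^\delta$ and $r(X^3)\ge g^\delta$. Hecke translates of the two cycles already generate subgroups of this rank.
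\end{enumerate}
\end{thm}

For these curves, part (1) is Qiu's conjecture with algebraic equivalence in place of rational equivalence. It covers the usual curves of level $\Gamma_0(\fN)$, $\Gamma_1(\fN)$ and $\Gamma(\fN)$. We do not treat arbitrary congruence subgroups, we obtain no uniformity in $F$, and we do not determine the finite set of exceptions.

\section{Heights of translates of the diagonal}\label{sec:heights}

In this section we define a trilinear height on the Hecke algebra and show that it can detect cycles modulo algebraic equivalence.

\subsection{Hecke correspondences}

For an ideal $\fa$ prime to $\fD\fN$, generated by an idele $a$, let $C_\fa$ be the correspondence $U\,{\rm diag}(a,a^{-1})\,U$. The matrix has determinant one, so $C_\fa$ preserves $X$. On $X$ it is symmetric, and by strong approximation it is given by one irreducible curve. Distinct ideals give distinct curves. The $C_\fa$ are multiplicative in coprime ideals, and $C_{\fp^j}$ is the sum over the vertices at distance $2j$ in the tree of ${\rm PGL}_2(F_\fp)$.

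Let $d(\fa)$ be the degree of $C_\fa$, and let $\cH$ be the commutative ring of integral combinations $t=\sum t(\fa)C_\fa$. We put
\[ \deg t=\sum t(\fa)d(\fa),\qquad \|t\|=\sum|t(\fa)|d(\fa). \]
The coefficient of the identity in $C_\fa C_\fb$ is $d(\fa)$ if $\fa=\fb$, and is zero otherwise. Let $\xi\in{\rm Pic}(X)_\Q$ be the Hodge class, scaled to have degree one. It satisfies $t\xi=(\deg t)\xi$.

We call a place $v$ \emph{uniformizing} if it is real or divides $\fD$. At such a place $X$ is the quotient of the complex or the Drinfeld upper half plane by an arithmetic group $\Gamma$ coming from a quaternion division algebra $B(v)$ split at $v$. This description is compatible with Hecke operators \cite{Va,YZZ}. We attach to $v$ a space $\Sigma_v$ with a measure and a distance.
\begin{itemize}
\item If $v$ is real, $\Sigma_v$ is $X(\C)$ with its hyperbolic measure and distance.
\item If $v$ is finite, then $B(v)$ is totally definite and $\Gamma$ acts on the tree at $v$, preserving the types of the vertices. We let $\Sigma_v$ be the quotient graph, with the quotient of the measure giving each edge mass one. We put $d(x,y)=r\log Nv$, where $r$ is the least number of steps between adjacent edges needed to pass from the edge of $x$ to that of $y$.
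\end{itemize}
In both cases $\vol(\Sigma_v)=M^{1+o(1)}$. The orders of finite subgroups of $\Gamma$ are bounded in terms of $F$. At a real place the translation lengths are also bounded below in terms of $F$. Hence, in the universal cover,
\begin{equation}\label{eq:orbit}
\#\{\gamma\in\Gamma: d(x,\gamma y)\le r\}\ll e^{2r}.
\end{equation}
Put $w(x,y)=1+\log^+(1/d(x,y))$ if $v$ is real, and $w=1$ otherwise.

\begin{lem}\label{lem:count}
Let $\fa\ne(1)$ have norm at most $Q$. For a uniformizing place $v$ and $R\ge0$,
\[ \int_{\Sigma_v}\sum_{x'\in C_\fa x,\ d(x,x')\le R}w(x,x')\,dx\ll(Qe^R)^AM^\ep. \]
The intersection number of $C_\fa$ with the diagonal of $X\times X$, and the trace of $C_\fa$ on $H^1(X)$, are $O(Q^AM^\ep)$. The number of elliptic points of $X$ is $O(M^\ep)$.
\end{lem}

\begin{proof}
This is the usual bound for the geometric side of the trace formula (compare \cite[Chapter 30]{Vo} and \cite{ABB}); we explain the uniformity. Enlarge $X$ to $X_U$ and unfold. We get a sum over nontrivial conjugacy classes $\alpha$ in $B(v)^\times/F^\times$. Each term is the adelic covolume of the torus $F(\alpha)^\times/F^\times$ times a product of local orbital integrals.

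Put $Z=Qe^R$ and $D=\tr(\alpha)^2/\Nrd(\alpha)-4\neq0$. If $\alpha$ contributes, then $\Nrd(\alpha)$ generates the square of an ideal, and the denominator and the archimedean absolute values of $D$ are $O(Z^A)$. The class of $\alpha$ is determined by $D$ and by $\Nrd(\alpha)$ modulo squares, so $O(Z^A)$ classes contribute. For each of them the product formula gives $\prod_u\max(|D|_u,|D|_u^{-1})\ll Z^A$. The discriminant of $F(\alpha)$, and hence the covolume, is also $O(Z^A)$.

Let $u\neq v$ be a finite place prime to $\fa$ at which $D$ is a unit. The orbital integral at $u$ is at most $1$ if $u\nmid\fD\fN$, and at most $2$ otherwise. At any other place it is bounded by a constant times a fixed power of $\max(|D|_u,|D|_u^{-1})|\fa|_u^{-1}$, with an extra factor $e^{AR}$ at $v$. This bound does not depend on the exponent of $u$ in $\fN$, because a quadratic congruence of discriminant $D$ has at most $2|D|_u^{-1}$ solutions modulo any power of $u$. The factors of $2$ multiply to $O(M^\ep)$, which proves the first estimate.

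Fixed points of $C_\fa$ and elliptic points are counted, with bounded multiplicities, by the elliptic terms of the same sum at a real place. The bound for the trace follows from the Lefschetz formula.
\end{proof}

In particular $g$ is comparable to the area of $X$ once $M$ is large, which we assume from now on.

\subsection{Metrized line bundles on $X\times X$}

Give the Poincar\'e bundle $\bar P$ on $J\times J$ its canonical adelic metric \cite{Z2}. We choose its sign so that its height function is minus the N\'eron--Tate pairing. For $t\in\cH$ let $\bL_t$ be the pullback of $\bar P$ under
\[ (x,y)\longmapsto(x-\xi,\ t(y-\xi)). \]
This adelic $\Q$-line bundle is additive in $t$. Let $\bar\theta$ be the restriction of $-\bL_1$ to the diagonal. Its curvature at $v$ is $2g\mu_v$, where $\mu_v$ is the canonical probability measure of Arakelov and Zhang \cite{Z1}. We define a linear form on $\cH^{\otimes3}$ by
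\[ \bh(t_1\otimes t_2\otimes t_3)=\bL_{t_1}\cdot\bL_{t_2}\cdot\bL_{t_3}. \]
By \cite[Theorem 2.3.5]{Z3}, $\bh(\Psi)$ is the Beilinson--Bloch pairing of the modified diagonal $\Delta_\xi$ with $\Psi\Delta_\xi$. We will only need the definition and three standard facts.

\begin{itemize}
\item \emph{Induction} \cite{CT}. If $\sigma$ is a rational section of $L_0$ on a variety of dimension $n$, then
\[ \bL_0\cdots\bL_n=\bL_1\cdots\bL_n\cdot{\rm div}(\sigma)+\sum_v\int-\log\|\sigma\|_v\,c_1(\bL_1)\cdots c_1(\bL_n). \]
\item \emph{Domination.} For rational $c>0$, put $\bar\Theta=\|t\|(c\,p_1^*\bar\theta+c^{-1}p_2^*\bar\theta)$. Then $\bar\Theta\pm\bL_t$ are semipositive, since they come from nef symmetric classes on $J\times J$. So replacing each factor $\bL_t$ of a mixed curvature measure by its $\bar\Theta$ gives an upper bound for the absolute value of the measure. For example,
\begin{equation}\label{eq:dom}
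|c_1(\bL_t)c_1(\bL_{t'})|\le8\|t\|\|t'\|g^2\,\mu_v\boxtimes\mu_v.
\end{equation}
At a finite place this product measure is carried by points $x\otimes y$.
\item \emph{Green functions.} Suppose $t=t't''$ with $\deg t'=\deg t''=0$. Then $\bL_t$ is the pullback of $\bar P$ under $(x,y)\mapsto(t'x,t''y)$. It therefore has a section with divisor $\sum t(\fa)C_\fa$, whose Green function at $v$ is N\'eron's local symbol $\cG_t(x,y)=\langle t'x,t''y\rangle_v$.
\end{itemize}

As a correspondence, $L_1$ is the projector onto $H^1(X)$, and $L_1^{\otimes3}\Delta=\Delta_\xi$. If $\deg t=0$ then $t=tL_1$. Thus $\Psi\Delta=\Psi\Delta_\xi$ whenever $\Psi$ is a combination of tensors of elements of degree zero, and such a cycle is homologically trivial.

\subsection{Algebraically trivial cycles}

Choose a prime $\fq\nmid\fD\fN$. We assume that it is inert in every field by which some form occurring in $H^1(X_U)$ has complex multiplication. Let $T_i\in\cH^{\otimes3}$ denote $C_\fq$ acting in the $i$th factor, and put
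\[ \Lambda=(T_1-T_2)(T_1-T_3)(T_2-T_3). \]

\begin{lem}\label{lem:level}
Let $Y$ be a smooth projective curve over $\bar\Q$. Any map $H^1(X)^{\otimes3}\to H^1(Y)(-1)$ induced by a correspondence vanishes on the image of $\Lambda$.
\end{lem}

\begin{proof}
We use $\ell$-adic cohomology, where the map is equivariant for an open subgroup of the Galois group. By \cite{Ca2}, $H^1(X_U)$ is a sum of two-dimensional representations $V$ attached to Hilbert newforms of parallel weight two. Each has two distinct Hodge--Tate weights, and $C_\fq$ acts on it by $N\fq\cdot\tr({\rm Frob}_\fq\mid\ad^0V)-1$.

We need only consider $V_1\otimes V_2\otimes V_3$ when the three eigenvalues are distinct. All CM forms have the same eigenvalue, so we may assume that $V_1$ and $V_2$ are not CM. For $V$ not CM, the Zariski closure of the image of any open subgroup contains ${\rm SL}(V)$ (see \cite{Ri}, whose argument applies over $F$). For $V$ with CM, a small open subgroup has abelian image.

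Suppose that two non-CM factors had isomorphic representations $\ad^0$ on an open normal subgroup. These representations would then differ by a character of ${\rm Gal}(\bar F/F)$. Both are self-dual of determinant one, so the square and the cube of the character would be trivial. The two eigenvalues would then agree, which we have excluded.

By Goursat's lemma, the closure of the image therefore contains ${\rm SL}(V_1)\times{\rm SL}(V_2)\times1$. Every nonzero quotient of $V_1\otimes V_2\otimes V_3$ thus has the form $V_1\otimes V_2\otimes V'$, and has at least three Hodge--Tate weights. But $H^1(Y)(-1)$ has only two.
\end{proof}

The next statement is an instance of the principle, due to Beilinson and Bloch \cite{Be,Blo}, that heights of algebraically trivial cycles are N\'eron--Tate heights. We give a direct proof.

\begin{prop}\label{prop:alg}
Let $\Psi\in\cH^{\otimes3}$. If a nonzero multiple of $\Psi\Delta$ is algebraically equivalent to zero, then $\bh(\Psi\Psi')=0$ for every $\Psi'$ divisible by $\Lambda$.
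\end{prop}

\begin{proof}
On $X^3\times X^3$ let $\bar\delta_i$ be the pullback of $\bL_1$ under $(x_i,y_i)$. For $1$-cycles $Z,Z'$ on $X^3$ put
\[ [Z,Z']=\bar\delta_1\bar\delta_2\bar\delta_3\cdot(Z\times Z'). \]
On a suitable finite cover of $X$, our correspondences become sums of maps. Bilinearity of $\bar P$ and self-adjointness of $\cH$ then give $[\Psi\Delta,\Psi'\Delta]=\bh(\Psi\Psi')$.

Put $Z'=\Psi'\Delta$. Algebraic equivalence descends from $\C$ to $\bar\Q$. So it suffices to prove $[W_a-W_b,Z']=0$ whenever $Y$ is a smooth projective curve over $\bar\Q$, $W\subset Y\times X^3$ is a surface dominating $Y$, and $a,b\in Y(\bar\Q)$. Let $\bar D$ be $\cO_Y(a-b)$ with a flat adelic metric. We compute $\bar D\bar\delta_1\bar\delta_2\bar\delta_3$ on the $3$-cycle $W\times Z'$ in two ways.

First apply induction to $\bar D$. This gives $[W_a-W_b,Z']$ plus integrals against $c_1(\bar\delta_1)c_1(\bar\delta_2)c_1(\bar\delta_3)$. Dominate this measure using the parameter $c$. Since $W$ has dimension two and $Z'$ has dimension one, the dominating measure has mass $O(c)$. Letting $c\to0$ shows that the measure is zero.

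Next apply induction to the three $\bar\delta_i$. All the integrals vanish because $\bar D$ is flat. What remains is the $\bar D$-height of the zero-cycle
\[ z={}^tW\bigl(L_1^{\otimes3}Z'\bigr) \]
on $Y$. Write $\Psi'=\Lambda\Psi''$. Then $z$ is the image of the homologically trivial cycle $\Psi''\Delta_\xi$ under ${}^tW\circ\Lambda\circ L_1^{\otimes3}$. By Lemma \ref{lem:level} this correspondence is zero on $H^3(X^3)$. Functoriality of the Abel--Jacobi map shows that $z$ is torsion in ${\rm Pic}^0(Y)$. Its height with respect to a flat bundle is therefore zero.
\end{proof}

\section{An asymptotic formula for the height}\label{sec:local}

We now evaluate $\bh$ on triples for which the first two divisors have no common component. We work with the following data:
\begin{itemize}
\item a prime $\fl\nmid\fD\fN$;
\item elements $t_1,t_2,t_3\in\cH$ supported on ideals prime to $\fl$, each a product of two elements of degree zero;
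\item a number $Q\le M$ which bounds $N\fl$ and the $\|t_i\|$.
\end{itemize}
Put $s=t_2C_\fl$. Let $\cS$ be the set of ideals $\fc$ occurring in some product $C_\fa C_\fb$ with $t_1(\fa)s(\fb)\ne0$. Every $\fc\in\cS$ is divisible by $\fl$ and has norm at most $Q^A$.

Applying induction twice gives
\begin{equation}\label{eq:dec}
\bh(t_1\otimes s\otimes t_3)=\sum_{\fa,\fb}t_1(\fa)s(\fb)\,h_{\bL_{t_3}}(C_\fa\cdot C_\fb)+\sum_v(I_v+I_v'),
\end{equation}
where
\[ I_v=\int_{X\times X}\cG_{t_1}\,c_1(\bL_s)c_1(\bL_{t_3}),\qquad I'_v=\sum_\fa t_1(\fa)\int_{C_\fa}\cG_s\,c_1(\bL_{t_3}). \]
At each place we will find a kernel $G$ such that $\cG_t(x,y)=G(x,ty)=G(tx,y)$. We then put
\[ \rho(x)=\sum_{\fc\in\cS}\ \sum_{x'\in C_\fc x}|G(x,x')|. \]
At a finite place, each term is extended to Berkovich points by continuity along the curve $C_\fc$. Domination bounds $c_1(\bL_{t_3})$ on $C_\fa$ by the pullbacks of $\mu_v$ under the two projections. Using $G(x,sy)$ for the first and $G(sx,y)$ for the second, we obtain
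\begin{equation}\label{eq:rho}
|I'_v|\ll Q^Ag\int\rho\,d\mu_v.
\end{equation}

\subsection{CM points}

If $(x,y)$ lies on $C_\fa\cap C_\fb$ in \eqref{eq:dec}, then each of $x$ and $y$ is fixed by some $C_\fc$ with $\fc\in\cS$. By Lemma \ref{lem:count} there are $O(Q^AM^\ep)$ such points, counted with multiplicity. Also
\[ |h_{\bL_{t_3}}(x,y)|\le Q\,\hat h(x-\xi)^{1/2}\,\hat h(y-\xi)^{1/2}. \]
So the following lemma shows that the first sum in \eqref{eq:dec} is $O(Q^AM^{1/2+\ep})$.

\begin{lem}
If $x$ is fixed by $C_\fc$ with $\fc\in\cS$, then $\hat h(x-\xi)\ll Q^AM^{1/2+\ep}$.
\end{lem}

\begin{proof}
A lift of $x$ is fixed by a non-central element $\alpha$ of unit norm, with $\fc\alpha$ contained in the Eichler order of the component. So $x$ has complex multiplication by $E=F(\alpha)$, and its order has discriminant of norm $O(Q^A)$. Write $x$ as the image of $Pb$, where $P$ is a point of the tower fixed by $E^\times$ and $b\in\hat B^\times$.

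Following \cite{YZZ}, realize each representation $\pi$ occurring in $H^1(X_U)$ as a complexified space of maps from the tower to an abelian variety, sending $\xi$ to zero. Its invariant pairing is $\vol(X_U)^{-1}f_1\circ f_2^\vee$. Then
\[ \hat h(x-\xi)=\vol(X_U)^{-1}\sum_\pi\sum_f\hat h(f(x)), \]
where $f$ runs over an orthonormal basis of $\pi^U$ consisting of pure tensors. There are $O(\vol(X_U))$ terms, so it suffices to bound each $\hat h(f(x))$.

Decompose $f(x)$ into eigencomponents $P_\chi$ for ${\rm Gal}(E^{\rm ab}/E)$. These are orthogonal, and only $O(Q^A)$ characters $\chi$ occur, each with conductor of norm $O(Q^A)$. Let $\omega$ be the quadratic character of $E/F$, and put $f'=\pi(b)f$. The Gross--Zagier formula \cite[Theorem 1.2]{YZZ} says that
\[ \hat h(P_\chi)=\frac{\zeta_F(2)L'(\frac12,\pi,\chi)}{4L(1,\omega)^2L(1,\pi,\ad)}\prod_u\alpha_u, \]
where
\[ \alpha_u=\frac{L(1,\omega_u)L(1,\pi_u,\ad)}{\zeta_u(2)L(\frac12,\pi_u,\chi_u)}\int_{E_u^\times/F_u^\times}(\pi_u(\tau)f'_u,f'_u)\chi_u(\tau)\,d\tau. \]
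Changing to measures which give volume one to the maximal compact subgroups costs a factor $O(Q^A)$. After this change, $\alpha_u=1$ at the finite places prime to $\fD\fN$ and to the discriminant of the order.

At the other places $\pi_u$ is tempered \cite{Bla}, so the ratio of local $L$-factors is bounded. If $E_u$ is a field, the integral is bounded. Suppose that $E_u$ is split and that $u^k$ exactly divides $\fN$. By \cite{CHH}, the matrix coefficient of $f'_u$ at an element of the torus of valuation $j$ is
\[ O\bigl(\min(1,\ (|j|+1)Nu^{k-|j|/2})\bigr), \]
so the integral is $O(1+k)$. Hence $\prod_u\alpha_u\ll Q^AM^\ep$.

Finally, $L(z,\pi,\chi)$ has conductor $O(Q^AM^2)$, so the convexity bound gives $L'(\frac12,\pi,\chi)\ll Q^AM^{1/2+\ep}$. We also have $L(1,\pi,\ad)\gg M^{-\ep}$ by \cite[Lemma 3]{BH}, and $L(1,\omega)\gg Q^{-A}$ by the class number formula.
\end{proof}

\subsection{Primes of good reduction}

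Let $v=\fp$ be prime to $\fD\fN$. Then $X$ has a smooth model over the ring of integers of $H$ at $\fp$, and the closures of the $C_\fa$ are finite over both factors. For sufficiently small level this is in \cite{Ca1} (see \cite{Bu} for $F=\Q$). In general we take a quotient by a finite group, which preserves smoothness of relative curves \cite{KM}.

We take for $G$ the intersection multiplicity $i(x,y)$ on this model, normalized by $-\log|\cdot|_v$. The measure $\mu_v$ is the point mass at the point $\zeta$ corresponding to the special fibre. By \eqref{eq:dom} the measure in $I_v$ is supported at $\zeta\otimes\zeta$, where $\cG_{t_1}$ vanishes. So $I_v=0$.

The value of $i(x,C_\fc x)$ at $\zeta$ is positive exactly when the closure of $C_\fc$ contains the diagonal of the special fibre.

\begin{lem}\label{lem:generic}
This value is positive if $\fc=\fp$. It is zero if $\fc$ has a prime factor other than $\fp$.
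\end{lem}

\begin{proof}
The Eichler--Shimura relation \cite[\S10.3]{Ca1} says that modulo $\fp$ we have
\[ C_\fp=\phi+{}^t\phi+(N\fp-1)\,{\rm id}, \]
where $\phi$ is the graph of a purely inseparable map of degree $N\fp^2$. This proves the first claim.

For the second, write $\fc=\fp^j\fb$ with $\fb\ne(1)$ prime to $\fp$. The curve parametrizing $C_\fb$ has good reduction, and its two projections $\alpha,\beta$ are separable modulo $\fp$. The components of $C_\fc$ modulo $\fp$ are the images of this curve under $(\alpha,\phi^n\beta)$ or $(\phi^n\alpha,\beta)$. If $n>0$, just one of the two maps is separable, so the image is not the diagonal.

It remains to exclude $\alpha=\beta$ modulo $\fp$. Add principal level at a prime not dividing $\fp\fb\fD\fN$, obtaining a Galois cover $X''\to X$ of genus at least two. Its special fibre is generically Galois with the same group. The lifted projections would satisfy $\alpha=\sigma\beta$ modulo $\fp$ for a deck transformation $\sigma$. Then $C_\fb$ would act on $H^1(X'')$ as $d(\fb)$ times an automorphism of finite order. This contradicts the Ramanujan bound.
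\end{proof}

For $\fp\neq\fl$ we conclude that $\rho(\zeta)=0$, so $I'_v=0$.

Now take $\fp=\fl$, and let $c_\fl$ be the value of $i(x,C_\fl x)$ at $\zeta$. It is a positive integral multiple of $\log N\fl$ for each embedding, so $c_\fl\ge\log2$. For $\fa$ prime to $\fl$, the curve $C_\fa$ has a single point over $\zeta$. The measure $c_1(\bL_{t_3})$ on $C_\fa$ is concentrated there, and by Lemma \ref{lem:count} its mass is
\[ L_{t_3}\cdot C_\fa=-\tr(t_3C_\fa\mid H^1(X))=-2g\,t_3(\fa)d(\fa)+O(Q^AM^\ep). \]
To find the value of $\cG_s$ at this point, take $(x,y)\in C_\fa$ with sufficiently general reduction. We have
\[ \cG_s(x,y)=\sum_\fb t_2(\fb)\sum_{y'\in C_\fb y}i(x,C_\fl y'). \]
The point $y'=x$ occurs once, for $\fb=\fa$, and contributes $t_2(\fa)c_\fl$. Every other $y'$ lies in $C_\fc x$ for some $\fc\ne(1)$ prime to $\fl$, and contributes zero by Lemma \ref{lem:generic}. So if we define
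\[ \nu(t_1\otimes t_2\otimes t_3)=\sum_\fa d(\fa)\,t_1(\fa)t_2(\fa)t_3(\fa), \]
we have shown:

\begin{prop}\label{prop:good}
The primes not dividing $\fD\fN$ contribute $-c_\fl\bigl(2g\,\nu(t_1\otimes t_2\otimes t_3)+O(Q^AM^\ep)\bigr)$ to \eqref{eq:dec}.
\end{prop}

\subsection{Real places and primes dividing the discriminant}

At a uniformizing place, the integrals are controlled by a Green kernel $G$ and by the kernel $K$ of the projection onto holomorphic forms or harmonic cochains. For the archimedean term of the untwisted height, a related comparison with the hyperbolic plane is made in \cite{JKSS}.

\begin{lem}\label{lem:kernels}
Let $v$ be uniformizing. There are kernels $G$ and $K$ on $\Sigma_v\times\Sigma_v$, with $G$ inducing the functions $\cG_t$, which have the following properties.
\begin{enumerate}
\item $g\mu_v=K(x,x)\,dx$, and $|c_1(\bL_t)c_1(\bL_{t'})|\ll|K(x,ty)K(x,t'y)|\,dx\,dy$.
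\item $|K|\ll1$, $\|K\|_2^2=g$, $|G|\ll M^\ep w$ and $\|G\|_2^2\ll M^{1+\ep}$.
\item $|G(x,y)|+|K(x,y)|\ll M^\ep(e^{-\eta d(x,y)}+M^{-\eta})$ if $d(x,y)\ge3$.
\item Suppose that $v$ is finite and $\fc\in\cS$. At a point of $C_\fc$ over $(x,x')\in\Sigma_v\times\Sigma_v$, the continuous extension of $G$ equals $G(x,x')$ if $d(x,x')>0$, and is $O(\log M)$ otherwise.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that $v$ is real. Let $H_\tau$ be the heat kernel and $\omega_j$ an orthonormal basis of holomorphic forms, and put
\[ G=2\pi\int_0^\infty\Bigl(H_\tau-\frac1{\vol(\Sigma_v)}\Bigr)d\tau,\qquad K(x,y)=\sum_j\omega_j(x)\overline{\omega_j(y)}. \]
We measure $K$ in the hyperbolic metric. The curvature of $\bL_t$ is a constant multiple of the imaginary part of $K(x,ty)$, which gives (1). The mean value inequality and \eqref{eq:orbit} give $|K|\ll1$.

We use two bounds for the heat kernel:
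\[ H_\tau(x,y)\le\frac1{4\pi\tau}\sum_\gamma e^{-d(x,\gamma y)^2/4\tau},\qquad \Bigl|H_\tau-\frac1{\vol(\Sigma_v)}\Bigr|\ll e^{-3\tau/16}\quad(\tau\ge\tfrac1{32}). \]
The second follows from the first and the spectral gap $\frac3{16}$, which holds by \cite{GJ} and the Jacquet--Langlands correspondence. Together with \eqref{eq:orbit} they give $|G|\ll w$ and
\[ \|G\|_2^2=4\pi^2\int_0^\infty\tau(\tr H_\tau-1)\,d\tau\ll\vol(\Sigma_v). \]
Splitting the integral defining $G$ at $\tau=\min(d(x,y),\log M)/32$ gives (3) for $G$. Off the diagonal, $K$ is a constant multiple of $\partial_x\bar\partial_yG$, and $G$ is harmonic in each variable up to terms of size $1/\vol(\Sigma_v)$. Interior estimates then give (3) for $K$.

Now suppose that $v$ is finite, and put $\lambda=Nv$. The graph $\Sigma_v$ is a skeleton of the Mumford curve $X$. Let $K$ be the kernel of the orthogonal projection from functions on oriented edges to harmonic cochains. It is bounded by the orders of the stabilizers.

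We may check (1) on the cover given by a torsion-free subgroup of $\Gamma$. The formula for $\mu_v$ is \cite[Lemma 3.7]{Z1}. Take a product of two edges $e,e'$, with coordinates $u,u'\in[0,1]$. There the canonical metric of $\bL_t$ has weight $\pm K(e,te')uu'\log\lambda$, up to an affine function. By \cite[Theorem 6.7]{Gu} the mixed curvature is the corresponding real Monge--Amp\`ere measure, which is $-2K(e,te')K(e,t'e')\,du\,du'$. By \eqref{eq:dom} there is no mass outside these squares.

Write $G=G_0+G_1$. Here $G_1$ is the Dirichlet Green function of the complement of the vertices in $X^{\rm an}$, and $G_0$ is the bilinear interpolation of the Green function on the vertices. The latter is $\frac{\log\lambda}{\lambda+1}(1-\mathsf P)^{-1}$ on functions of mean zero, where $\mathsf P$ is the random walk operator.

By \cite{Bla}, the eigenvalues of $\mathsf P$ other than $\pm1$ have absolute value at most $2\sqrt\lambda/(\lambda+1)\le\lambda^{-1/20}$. Expand the inverse as a geometric series on these eigenspaces. The kernel of $\mathsf P^j$ vanishes at vertices more than $j$ steps apart, and the eigenvalues $\pm1$ contribute $O(\lambda/\vol(\Sigma_v))$ to it. So for vertices $z,z'$ at least $r$ steps apart,
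\[ |G_0(z,z')|\ll\Bigl(\lambda^{-1-r/20}+\frac{r+1}{\vol(\Sigma_v)}\Bigr)\log\lambda. \]
On distinct edges $G_1$ vanishes, and $K\log\lambda$ is, up to sign, the second difference of $G_0$. On a single edge $G_1\ll\log\lambda$. This gives (3) and the pointwise bound in (2). The eigenvalue bound also gives $\|G\|_2^2\ll\vol(\Sigma_v)\log^2\lambda$.

For (4), only $G_1$ matters, and only when an element $\alpha$ of the double coset fixes an edge. Identify the annulus over this edge with $\lambda^{-1}<|z|<1$, and scale $\alpha=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ to lie in the Iwahori subgroup. The contribution of $\alpha$ is at most $-\log|\alpha z-z|$. On the skeleton of the annulus,
\[ |\alpha z-z|\ge|cz^2+(d-a)z-b|\ge\lambda^{-2}\,|(a-d)^2+4bc|^{1/2}\gg\lambda^{-2}Q^{-A}. \]
The last step is the bound for $D$ in the proof of Lemma \ref{lem:count}.
\end{proof}

\begin{prop}\label{prop:unif}
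At every uniformizing place, $|I_v|+|I'_v|\ll Q^AM^{1-\eta}$.
\end{prop}

\begin{proof}
Put $R=\beta\log M$, where $\beta>0$ is a small constant. In \eqref{eq:rho}, the terms with $d(x,x')>R$ contribute $O(Q^AM^{1-\eta\beta+\ep})$ by Lemma \ref{lem:kernels}(3). The other terms contribute $O((Qe^R)^AM^\ep)$, by Lemma \ref{lem:count} and parts (2) and (4) of Lemma \ref{lem:kernels}.

Next, we have
\[ |I_v|\ll\iint|G(x,t_1y)|\,|K(x,sy)|\,|K(x,t_3y)|\,dx\,dy. \]
Say that $(x,y)$ is \emph{near} $t$ if $x$ is within $R$ of a point of $C_\fa y$ for some $\fa$ with $t(\fa)\neq0$. Where $(x,y)$ is not near $t_1$, we bound the first factor by (3) and apply the Cauchy--Schwarz inequality to the other two. Where it is not near $s$, we do the same with the second factor. These regions contribute $O(Q^AM^{1-\eta\beta+\ep})$.

If $(x,y)$ is near both, then some $y_1\in C_\fa y$ is within $R$ of $x$, and within $2R$ of a point of $C_\fc y_1$ with $\fc\in\cS$. By Lemma \ref{lem:count} such points $y_1$ form a set of measure $O((Qe^R)^AM^\ep)$. By (2), the integral over the corresponding $x$ satisfies a bound of the same form. It remains to choose $\beta$ small.
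\end{proof}

\subsection{Primes dividing the level}\label{sec:level}

Let $v=\fp$, where $\fp^k$ exactly divides $\fN$ and $k\ge1$. Let $X'$ be the curve of level $\fN\fp^{-k}$, which has good reduction. We treat its geometric components separately, writing $\zeta$ for the point given by the special fibre. There are two degeneracy maps $\pi_0,\pi_k:X\to X'$, recording the source and the target of the cyclic isogeny. Put $S=\pi_0^{-1}(\zeta)=\pi_k^{-1}(\zeta)$.

We use Carayol's description of the reduction at full level $\fp^k$ \cite[\S9.4]{Ca1}. Over its field of constants, the model is smooth away from the supersingular points. The irreducible components of its geometric special fibre are labelled by a geometric connected component and a point of $\mathbb P^1(\cO_F/\fp^k)$, the kernel of the level structure. Elements of norm one away from $\fp$ preserve both labels. Passing to the quotient $X$, we get two consequences.
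\begin{itemize}
\item The components of $X^{\rm an}\setminus S$ with ordinary reduction are open discs. So $\mu_v$ is supported on the union of $S$ and the supersingular locus.
\item Each $C_\fa$ sends each point of $S$ to itself.
\end{itemize}

Let $G\ge0$ be the Dirichlet Green function of $X^{\rm an}\setminus S$. It commutes with $\cH$. By the second point, if $\deg t=0$ then the harmonic measure of the divisor $ty$ on $S$ is zero. So $G(\cdot,ty)$ is a N\'eron function for $ty$, and $G$ induces the functions $\cG_t$.

The maximum principle gives
\begin{equation}\label{eq:max}
G(x,y)\le i(\pi_jx,\pi_jy),\qquad \rho\le\rho'\circ\pi_j\qquad(j=0,k),
\end{equation}
where $\rho'$ is the function $\rho$ formed on $X'$. By Lemma \ref{lem:generic} we have $\rho'(\zeta)=0$. On the residue disc of a point $e$ we can write $\rho'=-\log|f|$, where $f$ is an integral power series whose reduction vanishes to a finite order $m_e$. The sum of the $m_e$ is the intersection number of $\sum_{\fc\in\cS}C_\fc$ with the diagonal of $X'$. So Lemma \ref{lem:count} gives
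\begin{equation}\label{eq:me}
\sum_em_e\ll Q^AM^\ep.
\end{equation}

\subsubsection{The case $k=1$}
Here $X$ has a skeleton with two vertices, which form $S$, and one edge for each supersingular point $e$. Each edge has length $O(\log N\fp)$, and has mass at most one for $g\mu_v$ by \cite[Lemma 3.7]{Z1}.

Along the edge $e$, the function $\rho'\circ\pi_0$ is concave. At the vertex where $\pi_0$ has local degree one, it has value zero and slope $m_e$. It is therefore $O(m_e\log N\fp)$ on the edge. By \eqref{eq:rho} and \eqref{eq:me} we get $I'_v\ll Q^AM^\ep$.

For $I_v$ we use \eqref{eq:dom}. The function $\cG_{t_1}$ vanishes at $x\otimes y$ if $x$ or $y$ is a vertex. On a product of edges $e\times e'$ it is $O(Q\log N\fp)$, and the measure has total variation $O(Q^A)$.

Moreover, $\cG_t$ vanishes identically on the product of the annuli over $e$ and $e'$ unless $e\in C_\fa e'$ for some $\fa$ with $t(\fa)\neq0$. If it vanishes for $t=s$, then $\bL_s$ is trivial as a metrized bundle on this open set. The measure is then zero there, since curvature measures are local \cite{CD}. So $e\times e'$ contributes only if $e$ and $e'$ are linked both by $t_1$ and by $s$. This forces $m_e>0$, and for each $e$ it leaves at most $Q$ choices of $e'$. Using \eqref{eq:me} again, we conclude:

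\begin{prop}\label{prop:iw}
If $\fp$ exactly divides $\fN$, then $|I_\fp|+|I'_\fp|\ll Q^AM^\ep$.
\end{prop}

\subsubsection{The case $k\to\infty$}
We now fix $B$, $\fp$, $\fq$, $\fl$ and the $t_i$, and take $\fN=\fp^k$. Constants may depend on the fixed data. The curve $X'$ and the function $\rho'$ no longer vary.

For a supersingular point let $\ha\in(0,1]$ be the truncated valuation of the Hasse invariant of its formal $\cO_{F_\fp}$-module, normalized so that a uniformizer $\varpi$ has valuation one. We recall what we need about canonical subgroups \cite{GoK}. A formal module $\mathcal F$ has at most one canonical subgroup of order $N\fp$. If $C$ is any other submodule of that order, then
\[ \ha(\mathcal F/C)\le\ha(\mathcal F)/N\fp, \]
and $\mathcal F[\varpi]/C$ is the canonical subgroup of $\mathcal F/C$.

A supersingular point $x$ of $X$ gives a cyclic chain of $k$ isogenies. At the middle of the chain, at least one of the two directions is not canonical. All later steps in that direction are then non-canonical. Therefore
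\[ \min\bigl(\ha(\pi_0x),\ha(\pi_kx)\bigr)\le N\fp^{-\lfloor k/2\rfloor}. \]
Points of $X'$ with $\ha\to0$ tend to $\zeta$, and $\rho'$ is continuous and vanishes at $\zeta$. So there are numbers $\ep_k\to0$ such that
\begin{equation}\label{eq:epk}
\min(\rho'\circ\pi_0,\rho'\circ\pi_k)\le\ep_k\quad\text{on the support of }\mu_v.
\end{equation}
By \eqref{eq:rho} and \eqref{eq:max}, we get $I'_v=o(g)$.

To treat $I_v$ we remove the toric part of $J$. A twist of the Steinberg representation with unramified central character has bounded conductor. So only finitely many forms of $\fp$-power level have such a component at $\fp$. Choose a nonzero polynomial $P\in\Z[T]$ vanishing at their $C_\fq$-eigenvalues, and put
\begin{equation}\label{eq:e}
\mathsf e=(C_\fq-d(\fq))\,P(C_\fq).
\end{equation}
By local-global compatibility \cite{Ca2}, the abelian variety $\mathsf eJ$ has potentially good reduction above $\fp$ for every $k$. We assume that the $t_i$ are divisible by $\mathsf e^2$.

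Then $\bL_s$ and $\bL_{t_3}$ are pulled back from $\mathsf eJ\times\mathsf eJ$. Over a finite extension, take a regular semistable model $\mathcal X$ of $X$ with smooth components $Y_z$, indexed by points $z\in X^{\rm an}$. The maps from $X$ to $\mathsf eJ$ extend to maps from $\mathcal X$ to the abelian scheme. So the two metrics are induced by line bundles $\mathcal L_s,\mathcal L_{t_3}$ on $\mathcal X\times\mathcal X$, which have degree zero on the rulings of each $Y_z\times Y_{z'}$.

The measure in $I_v$ is a sum of point masses at the $z\otimes z'$, with weights $\mathcal L_s\cdot\mathcal L_{t_3}$ computed on $Y_z\times Y_{z'}$. The Hodge index theorem bounds each weight in absolute value by $-\frac12(\mathcal L_s^2+\mathcal L_{t_3}^2)$. Summing over the components, the total variation is at most
\[ -\tfrac12(L_s^2+L_{t_3}^2)=\tfrac12\tr(s^2+t_3^2\mid H^1(X))=O(g). \]

Suppose that no curve $C_\fb$ with $s(\fb)\neq0$ has a point over $(z,z')$. Rescale the section of $\mathcal L_s$ so that it is generically a unit along $Y_z\times Y_{z'}$. Its divisor on that surface is then a sum of fibres. So $\mathcal L_s$ is numerically trivial there, and the weight is zero.

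A nonzero weight therefore occurs only if some such $C_\fb$ has a point $y$ over $(z,z')$. By \eqref{eq:dom}, $z$ must also lie in the support of $\mu_v$. Apply \eqref{eq:max}, and recall that a local equation of $C_\fa$ on $X'\times X'$ is at least as large at $z\otimes z'$ as at $y$. This gives
\[ |\cG_{t_1}(z\otimes z')|\ll\min\bigl(\rho'(\pi_0z),\rho'(\pi_kz)\bigr)\le\ep_k. \]
We conclude:

\begin{prop}\label{prop:deep}
If the fixed elements $t_i$ are divisible by $\mathsf e^2$, then $I_\fp+I'_\fp=o(g)$ as $k\to\infty$.
\end{prop}

\subsection{Collecting the terms}

The number of places that are real or divide $\fD\fN$ is $O(M^\ep)$, and $c_\fl\ge\log2$. We insert the bound for CM points and Propositions \ref{prop:good}, \ref{prop:unif}, \ref{prop:iw} and \ref{prop:deep} into \eqref{eq:dec}, and obtain the following.

\begin{thm}\label{thm:asymp}
If $\fN$ is squarefree, then
\[ -c_\fl^{-1}\,\bh(t_1\otimes t_2C_\fl\otimes t_3)=2g\,\nu(t_1\otimes t_2\otimes t_3)+O(Q^AM^{1-\eta}). \]
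In the situation of Proposition \ref{prop:deep}, the same formula holds with error $o(g)$.
\end{thm}

\section{Constructing independent cycles}

We now combine Proposition \ref{prop:alg} with Theorem \ref{thm:asymp}. The only missing ingredient is that the main term does not vanish.

\subsection{Positivity of the main term}

We extend $\nu$ linearly to $\cH^{\otimes3}$. It satisfies $\nu(\Psi\Psi')=\nu(\Psi)\nu(\Psi')$ when $\Psi$ and $\Psi'$ are supported on disjoint sets of primes.

\begin{lem}\label{lem:pos}
If $\Psi\in\Z[C_\fq]^{\otimes3}$ is nonzero, then $\nu(\Psi^2)\ge1$.
\end{lem}

\begin{proof}
Let $\mathcal V$ be the set of vertices of the tree at $\fq$ at even distance from a base vertex $o$. We view $\Psi$ as a symmetric kernel on $\mathcal V^3$, depending only on the three coordinatewise distances. Then $\nu(\Psi)=\sum_y\Psi((o,o,o),(y,y,y))$. Put
\[ \Phi(z_1,z_2,z_3)=\sum_{y\in\mathcal V}\Psi((y,y,y),(z_1,z_2,z_3)). \]
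The unimodular group ${\rm SL}_2(F_\fq)$ acts transitively on $\mathcal V$. So in an invariant sum we may fix $z_1=o$ instead of $y=o$, which gives
\[ \nu(\Psi^2)=\sum_{\mathbf z\in\mathcal V^3}\Psi((o,o,o),\mathbf z)\Phi(\mathbf z)=\sum_{z_2,z_3}\Phi(o,z_2,z_3)^2. \]

It remains to see that the integer-valued function $\Phi$ is nonzero. Among the triples of distances where $\Psi\ne0$, choose $(a,b,c)$ with the largest sum. Let $z_1,z_2,z_3$ be the ends of a tripod with centre in $\mathcal V$ and legs of these lengths. Every vertex other than the centre has a larger total distance to the $z_i$. So only the centre contributes to $\Phi(z_1,z_2,z_3)$, and this value is nonzero.
\end{proof}

\subsection{The choice of operators}

We first consider two cases.

\begin{itemize}
\item \emph{The level $\fN$ is squarefree.} No form in $H^1(X_U)$ has complex multiplication. Indeed, a form with CM by $E$ has no Steinberg component. It would thus be unramified at all finite places, so that $\fD=(1)$ and $[F:\Q]$ is odd. The quadratic character $\omega$ of $E/F$ would also be unramified at all finite places, and $\prod_u\omega_u(-1)=1$ would force $[F:\Q]$ to be even.

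We may therefore take any distinct primes $\fq,\fl\nmid\fD\fN$, and we choose them of norm $O(\log M)$. Put $\mathsf e=C_\fq-d(\fq)$.

\item \emph{The algebra $B$ and the prime $\fp$ are fixed, and $\fN=\fp^k$ with $k\to\infty$.} Any CM field that occurs is unramified outside $\fp$, so there are finitely many. Choose $\fq\nmid\fD\fp$ whose Frobenius in their compositum is complex conjugation. Fix a prime $\fl\nmid\fD\fp\fq$, and define $\mathsf e$ by \eqref{eq:e}.
\end{itemize}

In both cases $\fq$ satisfies the hypothesis of Lemma \ref{lem:level}. Put $\Psi_0=\Lambda^2\cdot(\mathsf e^2\otimes\mathsf e^2\otimes\mathsf e^2)$. For a prime $\fr\nmid\fq\fl\fD\fN$, put
\[ \Psi_\fr=\Psi_0\cdot(C_\fr\otimes1\otimes1+1\otimes C_\fr\otimes1+1\otimes1\otimes C_\fr). \]
These tensors are symmetric, and the cycles $\Psi_\fr\Delta=\Psi_\fr\Delta_\xi$ are homologically trivial and defined over $H$. From the definition of $\nu$ we find
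\[ \nu(\Psi_\fr^2)=3d(\fr)\nu(\Psi_0^2),\qquad \nu(\Psi_\fr\Psi_{\fr'})=0\quad(\fr\ne\fr'). \]

Consider the matrix with entries
\[ m_{\fr,\fr'}=-\frac1{2gc_\fl}\,\bh\bigl(\Psi_\fr\Psi_{\fr'}\cdot(1\otimes C_\fl\otimes1)\bigr). \]
By Theorem \ref{thm:asymp} and Lemma \ref{lem:pos}, it is a diagonal matrix with entries at least $1$, plus an error.

In the first case, let $\fr$ run over the allowed primes of norm at most $M^\beta$. The matrix has $O(M^\beta)$ rows, and each entry of the error is $O(M^{A\beta-\eta})$. So for a small constant $\beta$ and large $M$ it is invertible. In the second case, let $\fr$ run over any fixed finite set of allowed primes. The error tends to zero, so the matrix is invertible for large $k$.

By Proposition \ref{prop:alg}, a linear relation among the $\Psi_\fr\Delta$ modulo algebraic equivalence would give a vector in the kernel of this matrix. So we have proved:

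\begin{prop}\label{prop:indep}
In the first case, for large $M$, at least $g^{\beta/2}$ of the cycles $\Psi_\fr\Delta_\xi$ are linearly independent modulo algebraic equivalence. In the second case, the number of independent ones tends to infinity with $k$.
\end{prop}

\subsection{The Griffiths groups}

To pass to the Jacobian we use the usual relation between the two cycles \cite{CG}, \cite[Theorem 1.5.5]{Z3}, in the following form. Let $P_i$ be the pullback of the Poincar\'e bundle to $X^3\times J$ under $(x_i-\xi,z)$. For a $1$-cycle $Z$ on $J$, let $\kappa(Z)$ be the pushforward to $X^3$ of $P_1P_2P_3\cdot(X^3\times Z)$. The map $\kappa$ is induced by a correspondence, so it respects algebraic equivalence.

For $t\in\cH$ of degree zero, let $\iota_t:X\to J$ send $x$ to the class of $tx$. The pullback of $P_i$ under $\iota_t$ is the correspondence $t$, so $\kappa(\iota_{t*}X)=t^{\otimes3}\Delta$. The cycle
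\[ {\rm Cer}_t=\iota_{t*}X-\iota_{-t*}X \]
is defined over $H$ and is algebraically equivalent to the image of the Ceresa cycle under $t$. It satisfies $\kappa({\rm Cer}_t)=2\,t^{\otimes3}\Delta$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Each $\Psi_\fr$ is symmetric, and hence is a rational combination of cubes $t^{\otimes3}$ with $t\in\mathsf e^2\cH$. So the cycles of Proposition \ref{prop:indep} lie in the image under $\kappa$ of the span of the ${\rm Cer}_t$. This proves (3), with $\delta=\beta/2$. It also proves the assertions about $X$ in (1) and (2) in the two cases considered above.

Let $X\to X_1$ be a finite map of curves. It sends the Ceresa cycle and the modified diagonal of $X$ to positive multiples of those of $X_1$, modulo algebraic equivalence. So non-vanishing passes from $X_1$ to $X$. If the map is defined over $H$, then pulling back gives $r(X^3)\ge r(X_1^3)$. The Jacobian $J_1$ of $X_1$ is then an isogeny factor of $J$, so also $r(J)\ge r(J_1)$.

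Finally, take any sequence of pairs $(B,\fN)$ with $M\to\infty$. It has a subsequence of one of two kinds. Either the norm of $\fD\cdot{\rm rad}(\fN)$ tends to infinity, or $B$ is constant and a fixed prime $\fp$ divides $\fN$ to exponents $k\to\infty$. Accordingly, $X$ covers a curve of level ${\rm rad}(\fN)$ in the first case above, or a curve of level $\fp^k$ in the second. This proves (1) and (2).
\end{proof}

\end{document}
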